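\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\bk}{\mathbf k}
\newcommand{\ii}{\mathbf i}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Ai}{Ai}

\title{Local observables of Macdonald processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the contour--integral formula of Borodin, Corwin, Gorin and Shakirov for multilevel averages of Macdonald processes to local observables, and obtain the joint law of any finite set of rows. The vertex operators behind this formula also show that, for all fixed $0\le q,t<1$, the edge of a balanced Macdonald process converges to the Airy line ensemble. This proves a conjecture of Dimitrov on Hall--Littlewood plane partitions.
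\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Macdonald processes \cite{BC} are a two--parameter deformation of the Schur processes of \cite{O}, \cite{OR}. Their degenerations describe directed polymers, interacting particle systems, general $\beta$ random matrices and weighted plane partitions. Much of what is known about them comes from contour--integral formulas for averages. The basic result of this kind is the theorem of Borodin, Corwin, Gorin and Shakirov \cite[Theorem 1.1]{BCGS}, which computes multilevel averages of the elementary symmetric functions
$$
\E_r(\lambda)=e_r(y_1,y_2,\dots),\qquad y_i=q^{-\lambda_i}t^{i-1}.
$$
Similar formulas were later found for power sums \cite{GZ}, \cite{A} and for one--row Macdonald functions \cite{K} of the $y_i^{\pm1}$; see also \cite{FHHSY}.

All of these observables are exponential moments. For Schur processes one has more: the determinantal structure gives the probabilities of local events such as $\lambda_1\le L$, and it gives the Airy asymptotics at the edge. In this paper we obtain results of both kinds for general $q$ and $t$.

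\medskip

The \emph{formal Macdonald process} attached to sets of variables $A^1,\dots,A^N,B^1,\dots,B^N$ gives a sequence of partitions $(\lambda^1,\dots,\lambda^N)$ the weight
$$
\frac{P_{\lambda^1}(A^1)\,\prod_{m=2}^N\Big(\sum_\nu P_{\lambda^m/\nu}(A^m)Q_{\lambda^{m-1}/\nu}(B^{m-1})\Big)\,Q_{\lambda^N}(B^N)}{\prod_{i\le j}\Pi(A^i;B^j)}.
$$
Here $P$ and $Q$ are Macdonald functions and $\Pi(A;B)=\prod_{a\in A,\,b\in B}\Pi(ab)$. We use throughout
$$
\Pi(x)=\frac{(tx;q)_\infty}{(x;q)_\infty},\qquad h(x)=\frac{(qx;q)_\infty}{(tx;q)_\infty},\qquad \kappa=h(1).
$$
Write $\lambda^-=(\lambda_2,\lambda_3,\dots)$. For integers $L,k\ge0$ and a function $O$ on partitions, set
$$
\T_L(\lambda)=\one[\lambda_1\le L]\prod_{i\ge1}h(q^{L-\lambda_i}t^{i-1}),\qquad
(\cR_kO)(\lambda)=\one[\lambda_1=k]\,\T_k(\lambda)\,\T_k(\lambda^-)\,O(\lambda^-).
$$
On its support, $\T_L$ lies between two positive constants and equals $1+O(q^{L-\lambda_1})$. For $q=t$ it is an indicator function. Call an observable \emph{admissible} if it is obtained from the $\E_r$ and $\T_L$ by taking products and applying the operations $\cR_k$.

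We encode admissible observables by words. Each letter is a complex measure on pairs $(Z,W)$ of finite lists of points. The points lie on circles around the origin, and densities are taken with respect to $dz/(2\pi\ii z)$ in each free variable.
\begin{itemize}
\item $\mathsf E_r$: $Z=(z_1,\dots,z_r)$ lies on one circle, $W=qZ$, and the density is $\frac1{r!}\det\big[\frac1{1-tz_j/z_i}\big]_{i,j=1}^r$.
\item $\mathsf I_k$: $Z=(z)$, $W=\varnothing$, and the density is $z^{-k}$.
\item $\mathsf I_k^*$: $Z=\varnothing$, $W=(w)$, and the density is $w^{k}$.
\item $\mathsf T_L$: we sum over $n\ge0$. The lists $Z$ and $W$ have $n$ points each and lie on two circles with $q<|w/z|<1$. The density is
\end{itemize}
\begin{equation}\label{density}
\frac{\kappa^{2n}}{n!^2}\;\frac{\prod_{i,j}\Pi(z_i/w_j)\,\Pi(w_j/z_i)}{\prod_{i\ne j}\Pi(z_i/z_j)\,\Pi(w_i/w_j)}\;\prod_{i=1}^n\Big(\frac{w_i}{z_i}\Big)^L .
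\end{equation}
The words are
$$
\mathsf w(\E_r)=\mathsf E_r,\quad \mathsf w(\T_L)=\mathsf T_L,\quad \mathsf w(OO')=\mathsf w(O)\mathsf w(O'),\quad \mathsf w(\cR_kO)=\mathsf T_k\,\mathsf I_k\,\mathsf w(O)\,\mathsf I_k^*\,\mathsf T_k .
$$

\begin{theorem}\label{main}
Let $0<q,t<1$ and let $O_1,\dots,O_N$ be admissible. Write $\mathsf w(O_N)\cdots\mathsf w(O_1)=\mathsf L_1\cdots\mathsf L_M$, and let $m(i)$ be the level from which the letter $\mathsf L_i$ comes. Put
$$
F_m(z)=\prod_{j\ge m}\Pi(z;B^j)\Big/\prod_{j\le m}\Pi(z^{-1};A^j).
$$
Then, for the formal Macdonald process,
$$
\mathbb E\prod_{m=1}^NO_m(\lambda^m)=\int\prod_{i<j}\frac{\Pi(Z_j;W_i^{-1})\,\Pi(W_j;Z_i^{-1})}{\Pi(Z_j;Z_i^{-1})\,\Pi(W_j;W_i^{-1})}\;\prod_{i=1}^M\frac{\prod_{z\in Z_i}F_{m(i)}(z)}{\prod_{w\in W_i}F_{m(i)}(w)}\;\mathsf L_i(dZ_i,dW_i),
$$
where for $i<j$ the circles carrying $Z_j,W_j$ lie inside those carrying $Z_i,W_i$. The identity holds coefficientwise in the power sums of the $A^j$ and $B^j$, and for each coefficient the sums over the numbers of points converge absolutely.
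\end{theorem}

The case $O_m=\E_{r_m}$ becomes \cite[Theorem 1.1]{BCGS} after the substitution $v=1/(qz)$. The new observable $\cR_{k_1}\cdots\cR_{k_n}1$ is supported exactly on the event $\lambda_1=k_1,\dots,\lambda_n=k_n$. Its weight can be removed, so the theorem gives the joint law of any finite set of rows on any levels (Corollary \ref{sharp}). For $N=1$ and $O_1=\T_L$ it is a $(q,t)$--version of the Borodin--Okounkov formula \cite{BO}. That case is proved by a Gaussian average of the classical formula, a device used by Murthy \cite{Mu} for unitary matrix integrals.

\medskip

Our second result concerns probability measures. Consider specializations $\rho$ given by
$$
\Pi(z;\rho)=e^{\gamma z}\prod_{i\ge1}\Pi(\alpha_iz)(1+\beta_iz)=\exp\sum_{k\ge1}c_k(\rho)\frac{z^k}k,
$$
with nonnegative summable parameters $\alpha_i,\beta_i,\gamma$. We call them \emph{positive}. When all $\alpha_i,\beta_i<1$, put
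$$
\ell(\rho)=2\sum_kc_k(\rho),\qquad \sigma(\rho)^3=\sum_kk^2c_k(\rho).
$$
Sums and dilations of specializations are defined by $p_k(\rho\pm\rho')=p_k(\rho)\pm p_k(\rho')$ and $p_k(d\rho)=d^kp_k(\rho)$. A Macdonald process with positive $A^j,B^j$ is \emph{balanced} if for each level $m$ there are $d_m>0$ and $\rho_m$ with
$$
A^1+\dots+A^m=d_m\rho_m,\qquad B^m+\dots+B^N=d_m^{-1}\rho_m .
$$
Examples are all processes with Plancherel specializations, all measures proportional to $P_\lambda(\rho)Q_\lambda(\rho)$, and volume--weighted plane partitions. Let $\cA_1>\cA_2>\cdots$ be the stationary Airy line ensemble \cite{PS}, \cite{CH}.

\begin{theorem}\label{airy}
Fix $0\le q,t<1$ and $R<1$. Take a sequence of balanced Macdonald processes in which every $\rho_m$ has parameters $\alpha_i\le R$ and $\beta_i<1$. Assume that $\eps:=1/\sigma(\rho_1)\to0$ and $c_1(\rho_1)=O(\eps^{-3})$. Put
$$
\tau_m=\eps^{-1}\log(d_m/d_1),\qquad X_i^m=\eps\big(\lambda_i^m-\ell(\rho_m)\big).
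$$
\begin{enumerate}
\item[(i)] If $N$ is fixed and each $\tau_m$ converges, then the $X_i^m$ converge jointly in distribution to $\cA_i(\lim\tau_m)$.
\item[(ii)] Suppose that $\tau_m=(m-1)\delta$, where $\delta\to0$, $\eps^2=O(\delta)$ and $N\delta\to\infty$. Then the linear interpolations of $\tau_m\mapsto X_i^m$ converge jointly in distribution to the $\cA_i$, uniformly on compact subsets of $[0,\infty)$.
\end{enumerate}
\end{theorem}

The condition on $c_1$ is automatic if also $\beta_i\le R$. Transposition exchanges $q$ with $t$ and $\alpha$ with $\beta$, so the theorem applies to columns as well.

As an application, consider the measure of Vuleti\'c \cite{V} on plane partitions. It gives a plane partition with diagonal slices $\lambda^n$, $n\in\Z$, a probability proportional to
$$
r^{\sum_n|\lambda^n|}\prod_{n\le0}P_{\lambda^n/\lambda^{n-1}}(1)\prod_{n\ge0}Q_{\lambda^n/\lambda^{n+1}}(1),\qquad 0<r<1 .
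$$

\begin{corollary}\label{plane}
Fix $0\le q,t<1$ and $x\in\R$. Put $M=(1-r)^{-1}$, $f(x)=2\log(1+e^{-|x|/2})$ and $v=(2\cosh(x/4))^{-2/3}$. As $r\to1$, the linearly interpolated column lengths
$$
s\mapsto\frac{(\lambda^n)'_i-Mf(n/M)}{vM^{1/3}},\qquad n=xM+sM^{2/3},\quad i\ge1,
$$
converge jointly in distribution to $\cA_i(vs/2)$, uniformly on compact sets.
\end{corollary}

For $q=0$ this is the Airy line ensemble conjecture of Dimitrov \cite[Section 1.4]{D1}, who proved one--point convergence of the first column for $x\ne0$. The case $q=t$ goes back to \cite{FS}. For $q\neq t$, other one--point limits were obtained in \cite{B}, \cite{ABW}, and a two--point limit for Hall--Littlewood processes with small parameters in \cite{D2}. Aggarwal, Corwin and Hegde \cite{ACH} obtained the Airy line ensemble from the Hall--Littlewood ensembles of the homogeneous stochastic six--vertex model, using a Gibbs property and the characterization in \cite{AH}. We know of no earlier multilevel or multirow edge limit for fixed $0<q\ne t<1$.

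Our proof of Theorem \ref{airy} does not analyze the series in Theorem \ref{main}. It shows that the operators behind the letters $\mathsf I_k$ and $\mathsf I_k^*$ become free fermions at the edge, and the formula for $\E_r$ guarantees that these fermions miss no rows. Balance is what makes Hilbert space estimates available. We do not know how to remove it, and in particular Theorem \ref{airy} does not contain the result of \cite{ACH}.

\section{General definitions}

\subsection{Symmetric functions}
We follow \cite[Chapter VI]{M}. Let $\Lambda$ be the real algebra of symmetric functions in variables $X$, with the Macdonald scalar product. The bases $P_\lambda$ and $Q_\lambda=b_\lambda P_\lambda$ are dual, where
$$
b_\lambda=\prod_{(i,j)\in\lambda}\frac{1-q^{\lambda_i-j}t^{\lambda'_j-i+1}}{1-q^{\lambda_i-j+1}t^{\lambda'_j-i}} .
$$
With $\chi_k=(1-t^k)/(1-q^k)$ we have
$$
\Pi(A;B)=\exp\sum_k\frac{\chi_k}kp_k(A)p_k(B),\qquad h(x)=\frac1{(1-x)\Pi(x)}=\exp\sum_k\frac{1-\chi_k}kx^k .
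$$
Grouping the boxes of the first row by the heights of their columns gives, for $k=\lambda_1$,
\begin{equation}\label{bratio}
\frac{b_\lambda}{b_{\lambda^-}}=\prod_{i\ge1}\frac{h(q^{k-\lambda_{i+1}}t^{i-1})}{h(q^{k-\lambda_i}t^{i-1})}=\frac{\T_k(\lambda^-)}{\T_k(\lambda)}=\kappa^{-1}\big(1+O(q^{k-\lambda_2})\big).
\end{equation}

We identify a function $O$ on partitions with the operator $P_\lambda\mapsto O(\lambda)P_\lambda$. Examples are $D(\lambda)=|\lambda|$ and $S_j(\lambda)=\lambda_1+\dots+\lambda_j$. The symbol $\oint$ denotes the average over circles, $0^0=1$, and $c,C$ are positive constants that may change from line to line.

\subsection{Vertex operators}
Let $\Gamma_-(A)$ be multiplication by $\Pi(A;X)$. Its adjoint is $\Gamma_+(A):f(X)\mapsto f(X+A)$, and
\begin{equation}\label{comm}
\Gamma_+(B)\Gamma_-(A)=\Pi(A;B)\,\Gamma_-(A)\Gamma_+(B).
\end{equation}
Since $\Gamma_-(A)Q_\nu=\sum_\lambda P_{\lambda/\nu}(A)Q_\lambda$ and $\Gamma_+(B)Q_\lambda=\sum_\nu Q_{\lambda/\nu}(B)Q_\nu$, we have (cf.\ \cite{K})
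\begin{equation}\label{vev}
\mathbb E\prod_mO_m(\lambda^m)=\frac{\big\langle1,\ \Gamma_+(B^N)O_N\Gamma_-(A^N)\cdots\Gamma_+(B^1)O_1\Gamma_-(A^1)1\big\rangle}{\prod_{i\le j}\Pi(A^i;B^j)} .
\end{equation}
For finite lists $Z,W$ put $V(Z,W)=\Gamma_-(Z-W)\Gamma_+(W^{-1}-Z^{-1})$, and define
$$
\psi(z)=V(z,\varnothing)=\sum_{k\in\Z}\psi_kz^k,\qquad \psi^*(w)=V(\varnothing,w)=\sum_{k\in\Z}\psi_k^*w^{-k}.
$$
These operators go back to Jing \cite{J}. The operator $\psi_k$ raises degrees by $k$, and $\psi_k^*$ is its adjoint. For $\bk\in\Z^j$ write $\psi_\bk=\psi_{k_1}\cdots\psi_{k_j}$, let $\psi^*_\bk$ be its adjoint, and put $\Sigma\bk=k_1+\dots+k_j$.

\begin{lemma}\label{tri}
If $\Sigma\bk>S_j(\lambda)$, then $\psi_\bk^*P_\lambda=0$. If $k=\lambda_1$, then $\psi_k^*P_\lambda=P_{\lambda^-}$, and $\psi_kQ_{\lambda^-}-Q_\lambda$ is a combination of functions $Q_\mu$ with $\mu_1>k$.
\end{lemma}

\begin{proof}
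By \eqref{comm},
\begin{equation}\label{annih}
\psi^*(w_j)\cdots\psi^*(w_1)f=\frac{f(w_1^{-1},\dots,w_j^{-1},X)}{\prod_{a<b}\Pi(w_a/w_b)\,\prod_a\Pi(w_a;X)} .
\end{equation}
By triangularity, $P_\lambda(x_1,\dots,x_j,X)$ has degree at most $S_j(\lambda)$ in $x_1,\dots,x_j$. This gives the first claim. By the branching rule, the leading term of $P_\lambda(x,X)$ in $x$ is $x^{\lambda_1}P_{\lambda^-}(X)$. This gives the second. The third follows from the first two by taking adjoints.
\end{proof}

\section{Formal Macdonald processes and local observables}

\subsection{Single level observables}

\begin{proposition}\label{single}
On each graded component of $\Lambda$,
$$
\E_r=\int V(Z,W)\,\mathsf E_r(dZ,dW),\qquad \T_L=\int V(Z,W)\,\mathsf T_L(dZ,dW),
$$
and the sum over $n$ in the second formula converges absolutely.
\end{proposition}

\begin{proof}
An operator $O$ is determined by its symbol $\langle1,\Gamma_+(B)O\Gamma_-(A)1\rangle/\Pi(A;B)$. The symbol of $V(Z,W)$ is $\prod F(z_i)/\prod F(w_i)$, where $F(z)=\Pi(z;B)/\Pi(z^{-1};A)$. So the first formula is the identity
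$$
\sum_\lambda\E_r(\lambda)\frac{P_\lambda(A)Q_\lambda(B)}{\Pi(A;B)}=\frac1{r!}\oint\det\Big[\frac1{1-tz_j/z_i}\Big]\prod_{i=1}^r\frac{F(z_i)}{F(qz_i)}
$$
of \cite[Proposition 3.8]{BCGS}. We prove the second formula in three steps.

\smallskip
\noindent{\bf Step 1: reduction to Schur functions.}
By \cite[VI.9, (9.5) and Example 1]{M}, the polynomials $P_{\lambda'}(x_1,\dots,x_L;t,q)$, $\lambda_1\le L$, are orthogonal on the unit torus for the weight $\omega(x)=\prod_{i\ne j}(x_i/x_j;t)_\infty/(qx_i/x_j;t)_\infty$, and
\begin{align*}
\frac1{L!}\oint|P_{\lambda'}|^2\,\omega&=b_\lambda\prod_{j=1}^L\frac{(q;t)_\infty(q^{j-1}t;t)_\infty}{(t;t)_\infty(q^j;t)_\infty}\prod_{(i,j)\in\lambda}\frac{1-q^{L-j+1}t^{i-1}}{1-q^{L-j}t^i}\\
&=\Big(\frac{(q;t)_\infty}{(t;t)_\infty}\Big)^L\,b_\lambda\,\T_L(\lambda)\prod_{k\ge1}\chi_k .
\end{align*}
Put $g_k=1-\chi_k^{-1}=(q^k-t^k)/(1-t^k)$. Then
$$
\omega(x)=\Big(\frac{(q;t)_\infty}{(t;t)_\infty}\Big)^L\prod_{i\ne j}(1-x_i/x_j)\,\exp\sum_k\frac{g_k}k\,p_k(x)p_k(x^{-1}).
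$$
Integrate the function $\prod_i\prod_{a\in A}(1+ax_i)\prod_{b\in B}(1+b/x_i)$ against $\omega$. Multiplying this function by the last exponential is the same as applying
$$
\mathbb G=\exp\sum_kkg_k\,\frac{\partial}{\partial p_k(A)}\frac{\partial}{\partial p_k(B)} .
$$
The dual Cauchy identities for Macdonald and Schur functions \cite[VI, (5.4)]{M} therefore give
\begin{equation}\label{gauss}
\sum_\lambda\T_L(\lambda)P_\lambda(A)Q_\lambda(B)=\Big(\prod_k\chi_k^{-1}\Big)\;\mathbb G\sum_{\lambda_1\le L}s_\lambda(A)s_\lambda(B).
\end{equation}

\smallskip
\noindent{\bf Step 2: the identity as a power series in $q$ and $t$.}
By \cite{O}, the points $\lambda_i-i+1$ of a Schur measure form a determinantal process with kernel
$$
K(k,l)=\oint_{|w|<|z|}\frac{J(z)}{J(w)}\,\frac{z^{-k}w^l}{1-w/z},\qquad J(z)=\exp\sum_k\frac{p_k(B)z^k-p_k(A)z^{-k}}k .
$$
Expand $\det(1-K)_{\ell^2(k>L)}$ in its Fredholm series and use $\sum_{k>L}(w/z)^k=-(w/z)^L/(1-z/w)$. With $u_k=\sum_i(z_i^k-w_i^k)$ for $k\in\Z$, this gives
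\begin{equation}\label{schur}
\sum_{\lambda_1\le L}s_\lambda(A)s_\lambda(B)=\sum_{n\ge0}\frac1{n!^2}\oint C_n\prod_{i=1}^n\Big(\frac{w_i}{z_i}\Big)^L\exp\sum_k\frac{p_k(A)p_k(B)+p_k(B)u_k-p_k(A)u_{-k}}k,
\end{equation}
where
$$
C_n=\det\Big[\frac1{1-w_j/z_i}\Big]\det\Big[\frac1{1-z_i/w_j}\Big]=\frac{\prod_{i\ne j}(1-z_i/z_j)(1-w_i/w_j)}{\prod_{i,j}(1-w_j/z_i)(1-z_i/w_j)} .
$$
The $n$th term involves only partitions with at least $n$ points above $L$, so its degree in $A,B$ is at least $2n$. Treat $q,t$ as formal variables of degree $2$. Then $\mathbb G$ does not lower degrees, and we may apply it to \eqref{schur} termwise. The identity $e^{kg\partial_a\partial_b}e^{ab/k}=(1-g)^{-1}e^{ab/(k(1-g))}$, after a shift of $a$ and $b$, reads
$$
e^{kg_k\partial_a\partial_b}\exp\frac{ab+bu-au'}k=\chi_k\exp\frac{\chi_k(ab+bu-au')+(1-\chi_k)uu'}k .
$$
By \eqref{gauss}, the symbol of $\T_L$ is therefore
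\begin{equation}\label{gas}
\sum_{n\ge0}\frac1{n!^2}\oint C_n\exp\Big(\sum_k\frac{1-\chi_k}k\,u_ku_{-k}\Big)\prod_{i=1}^n\Big(\frac{w_i}{z_i}\Big)^L\frac{F(z_i)}{F(w_i)} .
\end{equation}
The exponential equals $\prod_{i,j}\frac{h(z_i/z_j)h(w_i/w_j)}{h(z_i/w_j)h(w_j/z_i)}$, so we have obtained the density \eqref{density}.

\smallskip
\noindent{\bf Step 3: convergence.}
Fix $0\le q,t<1$ and $\max(q,t)<r<1$. Take $|z_i|=1$ and $w_i=r\zeta_i$ with $|\zeta_i|=1$, and put $\delta_k=|p_k(z)-p_k(\zeta)|^2$. We have $|1-z_i/w_j|=r^{-1}|1-w_j/z_i|$, and $|1-x|\le r^{-1/4}|1-\sqrt r\,x|$ for $|x|=1$. Hence
$$
|C_n|\le\frac{r^{n^2/2}}{(1-\sqrt r)^{2n}}\prod_{i,j}\frac{|1-\sqrt r\,z_i/z_j|\,|1-\sqrt r\,\zeta_i/\zeta_j|}{|1-r\zeta_j/z_i|^2}\le\frac{r^{n^2/2}}{(1-\sqrt r)^{2n}}\exp\Big(-\sum_k\frac{r^k\delta_k}k\Big).
$$
Next, $|\operatorname{Re}(u_ku_{-k})-\delta_k|\le(r^k+r^{-k}-2)n^2$, and $1-\chi_k\le t^k\le r^k$. Also $\sum_k|1-\chi_k|(r^k+r^{-k}-2)=O((1-r)^2)$ as $r\to1$. So the product of $C_n$ and the exponential in \eqref{gas} has modulus at most
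$$
(1-\sqrt r)^{-2n}\exp\Big(n^2\big(\tfrac12\log r+O((1-r)^2)\big)\Big).
$$
For $r$ close to $1$ this is $O(e^{-cn^2})$. A small complex change of $q,t$ alters the exponent by at most $cn^2/2$. Each coefficient of $\prod F(z_i)/F(w_i)$ grows at most polynomially in $n$.

Thus each coefficient of \eqref{gas} converges absolutely and locally uniformly in a complex neighborhood of $[0,1)^2$. The coefficients of the symbol of $\T_L$ are also analytic near $[0,1)^2$. By Step 2 the Taylor series at $q=t=0$ agree, so the functions agree. Finally, \eqref{density} has no poles for $q<|w/z|<1$, so the ratio of the radii may be anywhere in this range.
\end{proof}

{\bf Remark.} For $q=L=0$ and $A=B=\varnothing$ the left side of \eqref{gauss} is $1/(t;t)_\infty$, and \eqref{gas} begins with $1+t/(1-t)^2$, as in the Durfee square identity. The Jack analogue of the torus integral in Step 1 appears in \cite{G}.

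\subsection{Multilevel observables}

\begin{lemma}\label{row}
For every function $O$ on partitions, $\cR_kO=\T_k\,\psi_k\,O\,\psi_k^*\,\T_k$.
\end{lemma}

\begin{proof}
By Lemma \ref{tri}, $\psi_k^*\T_kP_\lambda$ vanishes unless $\lambda_1=k$, and then it equals $\T_k(\lambda)P_{\lambda^-}$. By the same lemma and \eqref{bratio}, $\T_k\psi_kP_{\lambda^-}=\T_k(\lambda)\,b_\lambda b_{\lambda^-}^{-1}P_\lambda=\T_k(\lambda^-)P_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The integrals of $V$ against $\mathsf I_k$ and $\mathsf I_k^*$ are $\psi_k$ and $\psi_k^*$. By Proposition \ref{single} and Lemma \ref{row}, every admissible $O$ is therefore the product of the operators $\int V\,d\mathsf L$ over the letters $\mathsf L$ of $\mathsf w(O)$. Substitute these products into \eqref{vev}. Each factor is homogeneous, so a given coefficient involves only finitely many graded components of $\Lambda$. Hence the multiple sum converges absolutely.

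In each term, move every $\Gamma_+$ to the right by \eqref{comm}. The exchanges between the $A$'s and the $B$'s cancel the denominator of \eqref{vev}. The exchanges of the $i$th letter with the $A$'s and $B$'s give the factors $F_{m(i)}^{\pm1}$. Letters $i<j$ give $\Pi(Z_j-W_j;W_i^{-1}-Z_i^{-1})$. This series converges on the stated contours, which we may use because each letter is invariant under a common dilation of its circles.
\end{proof}

\subsection{Joint distributions}
Let $\varrho$ be the specialization with $p_j(\varrho)=(-1)^{j-1}(\chi_j-1)$, let $m_\nu$ be the monomial symmetric functions, and set
$$
\mathcal U_k=\sum_{d\ge0}q^{kd}\sum_{|\nu|=d}m_\nu(\varrho)\,\E_{\nu_1}\E_{\nu_2}\cdots .
$$

\begin{corollary}\label{sharp}
For bounded $O$ we have
$$
\one[\lambda_1\le k]=(\mathcal U_k\T_k)(\lambda),\qquad \one[\lambda_1=k]\,O(\lambda^-)=\big(\mathcal U_k\cdot\cR_k(\mathcal U_kO)\big)(\lambda),
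$$
and the sums over $d$ converge geometrically, uniformly in $k$ and $\lambda$. Iterating expresses the probability of any event $\{\lambda_i^m=k_i^m:\ i\le n_m,\ m\le N\}$ as a convergent series, with explicit coefficients, of the averages in Theorem \ref{main}.
\end{corollary}

\begin{proof}
By \cite[I, (4.2$'$)]{M}, the $d$th term of $\mathcal U_k$ is the coefficient of $u^d$ in $\prod_ih(uq^ky_i)^{-1}$. If $\lambda_1\le k$, then $q^ky_i\le t^{i-1}$. So this product is analytic and uniformly bounded for $|u|\le q^{-1/2}$. At $u=1$ it equals $1/\T_k(\lambda)$.
\end{proof}

\section{Estimates for the vertex operators}

From now on $0\le q,t<1$, and $\theta$ is a fixed number with $\max(q,t)<\theta<1$. Let $\cH$ be the Hilbert space completion of $\Lambda$. For $f:\Z\to\R$ write $\psi[f]=\sum_kf(k)\psi_k$ and $f_{[j]}(k)=f(k-j)$. Define numbers $\varsigma_j$ by
$$
\sum_{j\in\Z}\varsigma_jx^j=-x\,h(x)/h(x^{-1}),\qquad |x|=1.
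$$
Then $\varsigma_j=O(\theta^{|j|})$ and $\sum_j\varsigma_j=-1$.

\begin{lemma}\label{zf}
For $f,g\in\ell^2(\Z)$ we have $\|\psi[f]\|\le C\|f\|$, and the Zamolodchikov--Faddeev relations
$$
\psi[g]^*\psi[f]=\kappa^{-1}\langle f,g\rangle+\sum_j\varsigma_j\,\psi[f_{[j]}]\,\psi[g_{[j]}]^*,\qquad
\psi[g]^*\psi[f]^*=\sum_j\varsigma_j\,\psi[f_{[j]}]^*\,\psi[g_{[-j]}]^* .
$$
\end{lemma}

\begin{proof}
By the $q$--binomial theorem, the Taylor coefficients of $h$ and $1/h$ are
$$
h_j=\prod_{i=1}^j\frac{t-q^i}{1-q^i},\qquad \tilde h_j=\prod_{i=1}^j\frac{q-tq^{i-1}}{1-q^i}.
$$
By \eqref{comm},
$$
h(w/z)\psi(z)\psi^*(w)+\frac zw\,h(z/w)\psi^*(w)\psi(z)=V(z,w)\sum_{n\in\Z}(w/z)^n .
$$
Since $V(z,z)=1$, this says that on $\Lambda$
\begin{equation}\label{car}
\sum_{j\ge0}h_j\big(\psi_{k+j}\psi^*_{l+j}+\psi^*_{l-1-j}\psi_{k-1-j}\big)=\delta_{kl}.
\end{equation}

Let $v\in\Lambda$ and a finitely supported $f$ have norm $1$. Put $a_n=\|\psi[f_{[n]}]^*v\|^2$ and $a'_n=\|\psi[f_{[n-1]}]v\|^2$. By \eqref{car},
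\begin{equation}\label{pos}
\sum_{j\ge0}h_j(a_{n+j}+a'_{n-j})=1,\qquad n\in\Z .
\end{equation}
If $t\ge q$, then all $h_j\ge0$, so $a_0\le1$.

If $q>t$, then all $\tilde h_j\ge0$. We have $a_n=0$ for $n\gg0$ and $a'_n=0$ for $n\ll0$. By \eqref{pos}, the sequence $\sum_jh_ja_{n+j}$ is then bounded. Convolving with $\tilde h$ shows that $a_n$ is bounded, and the same holds for $a'_n$. So we may multiply \eqref{pos} at $n=i-i'$ by $\tilde h_i\tilde h_{i'}$ and sum over $i,i'\ge0$. This gives $\sum_i\tilde h_i(a_{-i}+a'_i)=\kappa^{-2}$, so $a_0\le\kappa^{-2}$. The norm bound follows.

For the first relation, replace $(k,l)$ in \eqref{car} by $(k+1-i,l+1-i)$, multiply by $\tilde h_i$ and sum over $i$. For the second, note that $z\,h(w/z)^{-1}\psi(z)\psi(w)=(z-w)V((z,w),\varnothing)$ is antisymmetric. Hence
$$
\sum_j\tilde h_j\psi_{k+j}\psi_{l-j}=-\sum_j\tilde h_j\psi_{l-1+j}\psi_{k+1-j}.
$$
Replace $(k,l)$ by $(k+i,l-i)$, multiply by $h_i$, sum over $i$, and take adjoints.
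\end{proof}

The next lemma says that long rows are always detected by the $\psi_k^*$.

\begin{lemma}\label{detect}
For $j\ge1$, $m\in\Z$ and $u\in\cH$,
$$
\big\|\one[S_j\ge m]\,u\big\|^2\le\frac{\kappa^j}{j!\,(1-q)}\sum_{\bk\in\Z^j}q^{(m-\Sigma\bk)_+}\|\psi_\bk^*u\|^2 .
$$
\end{lemma}

\begin{proof}
Both sides are additive over homogeneous components, so let $u\in\Lambda$. By \eqref{annih}, $\psi^*(w_j)\cdots\psi^*(w_1)u$ is an analytic vector--valued function near every torus $|w_1|=\dots=|w_j|\in(0,1)$, locally uniformly in $q,t$. By Parseval's identity the sums below converge and are continuous in $q,t$. So we may assume $q,t>0$.

Put $\mathcal D_n=\frac{\kappa^j}{j!}\sum_{\Sigma\bk=n}\psi_\bk\psi_\bk^*\ge0$ and $\mathcal D=\sum_nq^{-n}\mathcal D_n$. By \eqref{comm},
\begin{align*}
\mathcal D&=\frac{\kappa^j}{j!}\oint\psi(z_1)\cdots\psi(z_j)\,\psi^*(qz_j)\cdots\psi^*(qz_1)\\
&=\frac1{j!\,(1-t)^j}\oint\prod_{a\ne b}\frac{1-z_a/z_b}{1-tz_a/z_b}\,V(Z,qZ).
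\end{align*}
The Cauchy determinant and Proposition \ref{single} give $\mathcal D=t^{-j(j-1)/2}\E_j$. Thus $\mathcal D$ is diagonal and $\mathcal D\ge q^{-S_j}$.

Let $u_l=\one[S_j=l]u$. By Lemma \ref{tri}, $\mathcal D_nu_l=0$ for $n>l$. By the Cauchy--Schwarz inequality,
$$
\langle u_l,\mathcal Du_l\rangle=\langle u_l,\mathcal Du\rangle=\sum_{n\le l}q^{-n}\langle u_l,\mathcal D_nu\rangle\le\langle u_l,\mathcal Du_l\rangle^{1/2}\Big(\sum_{n\le l}q^{-n}\langle u,\mathcal D_nu\rangle\Big)^{1/2}.
$$
Hence $\|u_l\|^2\le\sum_{n\le l}q^{l-n}\langle u,\mathcal D_nu\rangle$. Now sum over $l\ge m$.
\end{proof}

For $\mu_1\le k$, let $\iota_k$ be the isometry that sends $P_\mu/\|P_\mu\|$ to $P_{(k,\mu)}/\|P_{(k,\mu)}\|$.

\begin{lemma}\label{insert}
If $v=\one[\lambda_1\le L]v$ and $k\ge L$, then $\|\kappa^{1/2}\psi_kv-\iota_kv\|\le C\theta^{(k-L)/2}\|v\|$.
\end{lemma}

\begin{proof}
Let $\|v\|=1$. By Lemmas \ref{zf} and \ref{tri},
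$$
\kappa\|\psi_kv\|^2=1+\kappa\sum_{j\le L-k}\varsigma_j\|\psi^*_{k+j}v\|^2=1+O(\theta^{k-L}).
$$
By Lemma \ref{tri} and \eqref{bratio}, the projection of $\kappa^{1/2}\psi_kv$ to $\{\lambda_1=k\}$ is $\iota_kv+O(\theta^{k-L})$. So the orthogonal part has squared norm $O(\theta^{k-L})$.
\end{proof}

\section{Balanced Macdonald processes}

\subsection{Transfer operators}
For a specialization $\rho$ as in Theorem \ref{airy}, put
$$
F_\rho(z)=\Pi(z;\rho)/\Pi(z^{-1};\rho)=\sum_{n\in\Z}F_{\rho,n}z^n\qquad(|z|=1).
$$
The function $G_\rho(\zeta)=\log\Pi(e^\zeta;\rho)$ is a sum of contributions of the separate parameters. So it is analytic and $O(c_1(\rho))$ in a fixed disc around $0$. Since $\ell=2G_\rho'(0)$ and $\sigma^3=G_\rho'''(0)$,
\begin{equation}\label{taylor}
\log F_\rho(e^\zeta)=\ell(\rho)\zeta+\sigma(\rho)^3\zeta^3/3+O(c_1(\rho)|\zeta|^5).
\end{equation}

\begin{lemma}\label{saddle}
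For small $u\ge0$ and $|\varphi|\le\pi$,
\begin{equation}\label{decay}
|F_\rho(e^{u+\ii\varphi})|\le F_\rho(e^u)\exp\big(-c\,u\,\sigma(\rho)^3\varphi^2\big).
\end{equation}
Suppose that $\eps\to0$, $\eps\sigma(\rho)\to1$ and $c_1(\rho)=O(\eps^{-3})$, and put $L=\lfloor\ell(\rho)\rfloor$. Then $|F_{\rho,L+n}|\le C\eps e^{-\eps n}$ for all $n$, and $\eps^{-1}F_{\rho,L+n}\to\Ai(x)$ whenever $\eps n\to x$.
\end{lemma}

\begin{proof}
It suffices to prove \eqref{decay} for a single parameter. For $\gamma$ or $\alpha_i$, all $c_k\ge0$ and $\sigma^3\le Cc_1$. The claim then follows from
$$
\log\frac{|F_\rho(e^{u+\ii\varphi})|}{F_\rho(e^u)}=-2\sum_kc_k\frac{\sinh ku}k(1-\cos k\varphi).
$$
For a parameter $\beta$ we have $\sigma^3=\beta(1-\beta)/(1+\beta)^3$. With $w_\pm=2\beta e^{\pm u}/(1+\beta e^{\pm u})^2$,
$$
\frac{|F_\rho(e^{u+\ii\varphi})|^2}{F_\rho(e^u)^2}=\frac{1-w_+(1-\cos\varphi)}{1-w_-(1-\cos\varphi)}\le1-(w_+-w_-)(1-\cos\varphi),
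$$
and $w_+-w_-\ge cu\beta(1-\beta)$.

Now compute $F_{\rho,L+n}$ on the circle $z=e^{\eps(1+\ii p)}$. By \eqref{taylor} and \eqref{decay}, $F_\rho(z)z^{-L}$ is $O(e^{-cp^2})$ and tends to $e^{(1+\ii p)^3/3}$. This gives the bound, and the limit follows by dominated convergence.
\end{proof}

Let $\eta$ run over real specializations with exponentially decaying power sums. The vectors $\Pi_\eta=\Pi(\eta;X)$ span a dense subspace of $\cH$, and
\begin{equation}\label{coherent}
\langle\Pi_{\eta'},\Pi_\eta\rangle=\Pi(\eta;\eta'),\qquad \langle\Pi_{\eta'},\psi_k\Pi_\eta\rangle=\Pi(\eta;\eta')\oint\frac{\Pi(z;\eta')}{\Pi(z^{-1};\eta)}\,z^{-k}.
\end{equation}
So the Weyl operator $\Theta_\rho:\Pi_\eta\mapsto\Pi(\rho;\rho)^{-1/2}\Pi(\rho;\eta)^{-1}\Pi_{\eta+\rho}$ is unitary, with inverse $\Theta_{-\rho}$, and
\begin{equation}\label{weyl}
\Theta_\rho^{-1}\psi_k\Theta_\rho=\sum_jF_{\rho,k-j}\,\psi_j .
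\end{equation}

Take levels $m<m'$ of a balanced process. Write $\rho=\rho_m$, $\rho'=\rho_{m'}$ and $s=d_m/d_{m'}$. The specializations
$$
\hat A=\rho'-s\rho=d_{m'}^{-1}(A^{m+1}+\dots+A^{m'}),\qquad \hat B=\rho-s\rho'=d_m(B^m+\dots+B^{m'-1})
$$
are positive. Hence $s\le c_1(\rho')/c_1(\rho)\le1/s$, so that $s\le1$, and
\begin{equation}\label{mass}
c_1(\hat A)+c_1(\hat B)=(1-s)\big(c_1(\rho)+c_1(\rho')\big).
\end{equation}
Also $G_{\rho'}(\zeta)=G_\rho(\zeta+\log s)+G_{\hat A}(\zeta)$. In the setting of Theorem \ref{airy} it follows that $\eps\sigma(\rho_m)\to1$ and $c_1(\rho_m)=O(\eps^{-3})$, uniformly for bounded $\tau_m$.

Acting on $\Pi_\eta$, we see that the contraction $U=\Theta_{\rho'}s^D\Theta_\rho^{-1}$ is a scalar multiple of $\Gamma_-(\hat A)s^D\Gamma_+(\hat B)$. For $m'=m+1$ the latter equals $d_{m+1}^{-D}\Gamma_-(A^{m+1})\Gamma_+(B^m)d_m^D$. Comparing with \eqref{vev}, we obtain for bounded observables
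\begin{equation}\label{transfer}
\mathbb E\prod_mO_m(\lambda^m)=\big\langle1,\ \widetilde O_N\,e^{-\eps(\tau_N-\tau_{N-1})D}\,\widetilde O_{N-1}\cdots e^{-\eps(\tau_2-\tau_1)D}\,\widetilde O_1\,1\big\rangle,
\end{equation}
where $\widetilde O_m=\Theta_{\rho_m}^{-1}O_m\Theta_{\rho_m}$. There is no constant factor, because both sides equal $1$ when all $O_m=1$.

\subsection{Finite--dimensional distributions}

\begin{proof}[Proof of Theorem \ref{airy}(i)]
Let $\mathbb H$ be the Banach space of bounded sequences in $\cH$ modulo null sequences, with norm $\limsup\|u\|$. Uniformly bounded sequences of operators act on $\mathbb H$. We show that each factor in \eqref{transfer} acts on a suitable subspace in a way that does not depend on $q$, $t$ or the specializations.

\smallskip
\noindent{\bf Step 1: free fermions.}
For real $f\in L^2(\R)$ put $f^\eps(k)=\eps^{-1/2}\int_{\eps k}^{\eps(k+1)}f$. Then $\langle f^\eps,g^\eps\rangle\to\langle f,g\rangle$, $f^\eps(0)\to0$, and $\|f^\eps_{[j]}-f^\eps\|\to0$ for each $j$. Let $\fa(f)$ and $\fa(f)^*$ be the operators on $\mathbb H$ given by $\kappa^{1/2}\psi[f^\eps]$ and its adjoint. Since $\sum\varsigma_j=-1$, Lemma \ref{zf} gives the canonical anticommutation relations
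$$
\{\fa(g)^*,\fa(f)\}=\langle f,g\rangle,\qquad \{\fa(f),\fa(g)\}=\{\fa(f)^*,\fa(g)^*\}=0 .
$$
Let $\Omega$ be the class of the constant sequence $1$. For degree reasons, $\fa(f)\Omega=0$ if $f$ is supported in $(-\infty,0]$, and $\fa(f)^*\Omega=0$ if $f$ is supported in $[0,\infty)$.

A \emph{polynomial vector} is a polynomial in these operators applied to $\Omega$. Let $\cK\subset\mathbb H$ be the closure of the polynomial vectors. The relations above determine the limits of all their scalar products. So $\cK$ is a Hilbert space, namely the fermionic Fock space with the negative half--line filled, and $(\cK,\fa,\Omega)$ does not depend on our data. Call an operator on $\mathbb H$ \emph{universal} if it preserves $\cK$ and its restriction to $\cK$ does not depend on $q$, $t$ or the specializations.

If $0\le\Delta\to\Delta_0$, then the sequence $e^{-\eps\Delta D}$ is universal. Indeed, it fixes $\Omega$, and for compactly supported $f$, moving it to the right replaces $\fa(f)$ by $\fa(e^{-\Delta_0x}f)$ and $\fa(f)^*$ by $\fa(e^{\Delta_0x}f)^*$.

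\smallskip
\noindent{\bf Step 2: the Airy transform.}
Fix a level with specialization $\rho$. Put $L=\lfloor\ell(\rho)\rfloor$ and $\tilde\psi_k=\Theta_\rho^{-1}\psi_{L+k}\Theta_\rho$. These operators also satisfy Lemma \ref{zf}. By \eqref{weyl}, $\tilde\psi[g]=\psi[\mathbb Fg]$, where $(\mathbb Fg)(j)=\sum_kF_{\rho,L+k-j}\,g(k)$. The map $\mathbb F$ is unitary, because $|F_\rho|=1$ on the unit circle. So is the Airy transform $(\mathbb Af)(y)=\int\Ai(x-y)f(x)\,dx$.

Lemma \ref{saddle} gives $\langle\mathbb Ff^\eps,g^\eps\rangle\to\langle\mathbb Af,g\rangle$ for $f,g\in C_c(\R)$, and hence for all $f,g\in L^2(\R)$. Taking $g=\mathbb Af$ gives $\|\mathbb Ff^\eps-(\mathbb Af)^\eps\|\to0$. So the sequence $\kappa^{1/2}\tilde\psi[f^\eps]$ acts on $\mathbb H$ as $\fc(f):=\fa(\mathbb Af)$.

Fix $x\in\R$ and an orthonormal basis $g_1,g_2,\dots$ of $L^2(x,\infty)$. For $u\in\cK$ put $N_x(u)=\sum_i\|\fc(g_i)^*u\|^2$. This does not depend on the basis.

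\smallskip
\noindent{\bf Step 3: counting particles.}
Let the sequence $u$ be a fixed polynomial in operators $\tilde\psi[f^\eps]$ and $\tilde\psi[f^\eps]^*$ applied to $1$. We claim that
\begin{equation}\label{count}
\limsup\ \kappa\sum_{k\ge x/\eps}\|\tilde\psi_k^*u\|^2\le N_x(u)<\infty .
\end{equation}

Call a sequence of functions $\Phi:\Z\to\cH$ \emph{tame} if, for every $x$ and every $\eta>0$, there are finitely many $f_i\in L^2(\R)$ and bounded sequences $w_i$ in $\cH$ such that
$$
\limsup\sum_{k\ge x/\eps}\Big\|\Phi(k)-\sum_if_i^\eps(k)w_i\Big\|^2<\eta .
$$
Tameness is preserved by linear combinations, by fixed shifts of $k$, and by uniformly bounded operators on $\cH$. We show by induction on the degree that $k\mapsto\tilde\psi_k^*u$ is tame.

For $u=1$ we have $\tilde\psi_k^*1=\sum_{j\ge0}F_{\rho,L+k+j}\,\psi^*_{-j}1$. By Lemma \ref{saddle}, $\eps^{-1}F_{\rho,L+k+j}$, as a step function of $(a,b)=(\eps k,\eps j)$, converges to $\Ai(a+b)$ in $L^2((x-1,\infty)\times(0,\infty))$. Approximate this limit by a finite sum of products $f_i(a)f_i'(b)$, and put $w_i=\sum_{j\ge0}f_i'^{\,\eps}(j)\psi^*_{-j}1$. The norm bound in Lemma \ref{zf} gives tameness.

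For the inductive step, Lemma \ref{zf} gives
\begin{align*}
\tilde\psi_k^*\,\tilde\psi[f^\eps]u&=\kappa^{-1}f^\eps(k)u+\sum_j\varsigma_j\,\tilde\psi[f^\eps_{[j]}]\,\tilde\psi^*_{k+j}u,\\
\tilde\psi_k^*\,\tilde\psi[f^\eps]^*u&=\sum_j\varsigma_j\,\tilde\psi[f^\eps_{[j]}]^*\,\tilde\psi^*_{k-j}u .
\end{align*}
Every term is tame. The $\ell^2$ norm of the $j$th term over $k\ge x/\eps$ is $O(\theta^{|j|}(1+|j|)^{1/2})$, uniformly for small $\eps$. So the sums are tame.

In the definition of tameness we may take the $f_i$ orthonormal in $L^2(x,\infty)$. Projecting $\Phi(k)=\tilde\psi_k^*u$ onto the span of the $f_i^\eps$ then shows that the left side of \eqref{count} is at most $\kappa\eta+\sum_i\|\fc(f_i)^*u\|^2$. This is finite and at most $\kappa\eta+N_x(u)$. Conversely, by Bessel's inequality the left side of \eqref{count} is at least $N_x(u)$. This proves \eqref{count}.

\smallskip
\noindent{\bf Step 4: the particles are the rows.}
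Let $\cK_x=\{v\in\cK:N_x(v)=0\}$. The operators $n_i=\fc(g_i)\fc(g_i)^*$ are commuting orthogonal projections on $\cK$, and $\sum_i\|n_iu\|^2=N_x(u)$ is finite on a dense set. So $\cK$ is the orthogonal sum of the joint eigenspaces on which only finitely many $n_i$ equal $1$. These are the spaces $\fc(g_{i_1})\cdots\fc(g_{i_p})\cK_x$.

For a unit vector $v\in\cK_x$, the map $f_1\wedge\dots\wedge f_p\mapsto\fc(f_1)\cdots\fc(f_p)v$ is an isometry on $\bigwedge^pL^2(x,\infty)=L^2(\{x_1>\dots>x_p>x\})$. Hence $\cK$ is the closed span of the vectors
\begin{equation}\label{vectors}
\fc(f_1)\cdots\fc(f_p)v,\qquad p\ge0,\quad v\in\cK_x,
\end{equation}
where the $f_i$ are supported in disjoint compact intervals $I_1>\dots>I_p>x$.

We claim that for $v\in\cK_x$ and $x'>x$,
\begin{equation}\label{empty}
\one[\lambda_1\ge L+x'/\eps]\,\Theta_\rho v=0\quad\text{in }\mathbb H .
\end{equation}
Given $\eta>0$, choose a polynomial vector $u'$ within $\eta$ of $v$, and put $u=\prod_{i\le n}(1-n_i)u'$. Then $\|u-v\|\le\eta$, and $N_x(u)\le\sum_{i>n}\|n_iu'\|^2\le\eta^2$ for large $n$. Apply Lemma \ref{detect} with $j=1$ to $\Theta_\rho u$. By \eqref{count}, the indices $k\ge L+x/\eps$ contribute at most $C\eta^2+o(1)$. The others contribute $O(\theta^{(x'-x)/\eps})$. Letting $\eta\to0$ proves \eqref{empty}.

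Now let $O(\lambda)=\prod_{i=1}^n\phi_i\big(\eps(\lambda_i-\ell(\rho))\big)$ with $\phi_i\in C_c(\R)$. Choose $x$ so that all $\phi_i$ vanish on $(-\infty,x+1]$. Given a vector \eqref{vectors}, choose $x'\in(x,x+1)$ below all its intervals. By \eqref{empty}, $\Theta_\rho v$ has a representative $v^\circ$ supported on $\lambda_1<L+x'/\eps$. Applying Lemma \ref{insert} $p$ times, with exponentially small errors, we find that \eqref{vectors} is represented by
$$
\Theta_\rho^{-1}\sum_{k_1,\dots,k_p}f_1^\eps(k_1)\cdots f_p^\eps(k_p)\;\iota_{L+k_1}\cdots\iota_{L+k_p}v^\circ .
$$
So $\Theta_\rho^{-1}O\Theta_\rho$ kills \eqref{vectors} if $p<n$. If $p\ge n$, it replaces $f_i$ by $\phi_if_i$ for $i\le n$. Thus it is universal.

\smallskip
\noindent{\bf Step 5: identification.}
For observables of this form, every factor in \eqref{transfer} is universal. So the average converges to a limit that depends only on the test functions and on the numbers $\lim(\tau_m-\tau_{m-1})$. We may evaluate it in one example.

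Take $q=t$ and fixed $\tau_1\le\dots\le\tau_N$. Let $d_m^{\pm1}\rho_m$ be the Plancherel specializations with $\gamma=T\pm\tau_mT^{2/3}$. This is the multilayer polynuclear growth droplet. By \cite{PS} (see also \cite{DNV}), as $T\to\infty$ the variables $T^{-1/3}(\lambda_i^m-2T)+\tau_m^2$ converge jointly to $\cA_i(\tau_m)$. Here $\ell(\rho_m)=2T-\tau_m^2T^{1/3}+o(1)$, $\sigma(\rho_m)\sim T^{1/3}$ and $T^{1/3}\log d_m\to\tau_m$. So the universal limit is the Airy average. Vague convergence to a probability measure implies convergence in distribution.
\end{proof}

\subsection{Tightness}
Assume the hypotheses of Theorem \ref{airy}(ii). Write $X_i(\tau_m)=X_i^m$ and $Y_j=X_1+\dots+X_j$. It will be enough to control upward increments of the $Y_j$.

\begin{lemma}\label{incr}
Fix $j$, $K$ and $T$. For $|y|\le K$ and grid points $\tau<\tau'\le T$ with $\Delta=\tau'-\tau$ small,
$$
\mathbb P\big(X_1(\tau)\le K,\ Y_j(\tau)\le y,\ Y_j(\tau')\ge y+\Delta^{1/4}\big)\le C\exp(-c\Delta^{-1/4}).
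$$
\end{lemma}

\begin{proof}
Let $\rho,\rho',\hat A,\hat B,U$ and $s=e^{-\eps\Delta}$ belong to the two levels. The function
$$
g(z)=\sum_dg_dz^d=\Pi(z/s;\hat A)\,\Pi(z^{-1};\hat B)=F_{\rho'}(z/s)/F_\rho(z)
$$
has nonnegative coefficients. Comparing matrix elements by \eqref{coherent} gives
$$
\psi_k^*U=U\,\psi[f^{(k)}]^*,\qquad f^{(k)}(l)=s^kg_{k-l}.
$$
Put $\hat k=\eps(k-\ell(\rho'))$ and $\check l=\eps(l-\ell(\rho))$. By \eqref{taylor}, $s^kg(1)\le Ce^{-\Delta\hat k}$. By \eqref{decay} and Fourier inversion, $g_d\le C\eps\Delta^{-1/2}g(1)$. By \eqref{taylor} and \eqref{mass}, for small real $\vartheta$,
$$
\log\frac{g(e^\vartheta)}{g(1)}=\big(\ell(\rho')-\ell(\rho)\big)\vartheta+O\big(\Delta^2\eps^{-1}|\vartheta|+\Delta\eps^{-2}\vartheta^2\big).
$$
Since $\eps=O(\sqrt\Delta)$, we may use $\vartheta=\pm c\eps/\sqrt\Delta$ in Markov's inequality. Together these bounds give
\begin{equation}\label{tail}
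\sum_{l:\,|\hat k-\check l|\ge\eta}f^{(k)}(l)^2\le C\eps\Delta^{-1/2}\,e^{-2\Delta\hat k}\,e^{-c\eta/\sqrt\Delta},\qquad \eta\ge0 .
\end{equation}

Let $v$ be the projection of $\Theta_\rho1$ to $\{X_1\le K,\ Y_j\le y\}$. For $\bk\in\Z^j$ put
$$
\hat\Sigma=\hat k_1+\dots+\hat k_j,\qquad \nu=\max\big(0,\ \hat\Sigma-y,\ \hat k_1-K,\dots,\hat k_j-K\big).
$$
We claim that
\begin{equation}\label{claim}
\|\psi_\bk^*Uv\|^2\le\big\|\psi[f^{(k_j)}]^*\cdots\psi[f^{(k_1)}]^*v\big\|^2\le C(\eps\Delta^{-1/2})^j\,e^{-2\Delta\hat\Sigma}\,e^{-c\nu/\sqrt\Delta}.
\end{equation}
For $\nu=0$ this follows from \eqref{tail} and Lemma \ref{zf}.

If $\nu=\hat\Sigma-y$, split each $f^{(k_i)}$ into its part on $\check l>\hat k_i-\nu/j$ and a remainder. By Lemma \ref{tri}, the product of the first parts kills $v$. Every other term contains a remainder, which is bounded by \eqref{tail}.

If $\nu=\hat k_i-K$, move the $i$th factor to the right by Lemma \ref{zf}. This shifts $f^{(k_i)}$ by some amount $d$. The terms with $\eps|d|>\nu/2$ have total coefficient $O(e^{-c\nu/\eps})$. In the other terms only the values with $\check l\le K+\nu/2$ act nontrivially on $v$, and \eqref{tail} applies. This proves \eqref{claim}.

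By \eqref{transfer}, the probability in the lemma is at most $\|\one[Y_j(\tau')\ge y+\Delta^{1/4}]\,Uv\|$. By Lemma \ref{detect} and \eqref{claim}, its square is at most
$$
C\Delta^{-j/2}\,\eps^j\sum_\bk e^{-2\Delta\hat\Sigma}\,e^{-c\mu/\sqrt\Delta},\qquad \mu=\nu+(y+\Delta^{1/4}-\hat\Sigma)_+ .
$$
We always have $\mu\ge\Delta^{1/4}$ and $\max_i|\hat k_i|\le j(K+\mu)$. So this Riemann sum is $O(\exp(-c\Delta^{-1/4}))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{airy}(ii)]
Fix $j,K,T$, and let $\bar Y$ be $Y_j$ truncated to $[-K,K]$. Let $\mathcal B$ be the event $\max_{[0,T]}X_1>K$ if $j>1$, and the empty event if $j=1$.

Apply Lemma \ref{incr} with $y\in\Delta^{1/4}\Z$ to all dyadic grid intervals of lengths $\Delta=2^n\delta\le\Delta_0$. Outside $\mathcal B$ and an event of probability $O(\Delta_0)$, the increment of $\bar Y$ over each such interval is at most $2\Delta^{1/4}$. Every grid interval is a union of dyadic ones, with at most two of each length. Hence, outside the same events,
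$$
\bar Y(\tau'')-C\Delta_0^{1/4}\le\bar Y(\tau')\le\bar Y(\tau)+C\Delta_0^{1/4}
$$
for all grid points $\tau\le\tau'\le\tau''\le\tau+\Delta_0$ in $[0,T]$.

Thus $\bar Y$ is controlled by its values on a finite mesh of size about $\Delta_0$. By part (i), these converge to the values of the truncation of $\cA_1+\dots+\cA_j$, which is continuous. For large $K$ and small $\Delta_0$, the truncation is therefore inactive and the modulus of continuity of $Y_j$ is small, outside $\mathcal B$ and an event of small probability. This proves tightness of $Y_1$. It follows that $\mathcal B$ has small probability for large $K$, so every $Y_j$ is tight. Part (i) identifies the limit.
\end{proof}

\subsection{Plane partitions}

\begin{proof}[Proof of Corollary \ref{plane}]
Distribute the factor $r^{\sum|\lambda^n|}$ among the skew functions by homogeneity, and sum out the slices outside a finite interval by the skew Cauchy identity. The remaining slices form a Macdonald process. Let $\xi=(r^{1/2},r^{3/2},\dots)$. At slice $n$, the two total specializations are $r^{\max(-n,0)}\xi$ and $r^{\max(n,0)}\xi$. So the process is balanced, with $d_n=r^{-n/2}$ and $\rho_n=r^{|n|/2}\xi$.

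By duality \cite[VI, (7.16)]{M}, the transposed slices form a balanced $(t,q)$--Macdonald process in which $\rho_n$ has parameters $\beta_j=r^{|n|/2+j-1/2}$, $j\ge1$. For $n=xM+O(M^{2/3})$, comparison of sums with integrals gives $c_1(\rho_n)=O(M)$ and
$$
\ell(\rho_n)=2\sum_j\frac{\beta_j}{1+\beta_j}=Mf(n/M)+O(1),\qquad \sigma(\rho_n)^3=\sum_j\frac{\beta_j(1-\beta_j)}{(1+\beta_j)^3}\sim v^3M .
$$
The time step is $\delta=\frac12\eps^{-1}\log(1/r)\sim\frac v2M^{-2/3}$, which has order $\eps^2$. Apply Theorem \ref{airy}(ii) starting from the slice $\lfloor xM-KM^{2/3}\rfloor$, for arbitrary $K$, and use the stationarity of the Airy line ensemble.
\end{proof}

\begin{thebibliography}{FHHSY}

\bibitem[ABW]{ABW} A.~Aggarwal, A.~Borodin, M.~Wheeler. Deformed polynuclear growth in $(1+1)$ dimensions. arXiv:2108.06018.

\bibitem[ACH]{ACH} A.~Aggarwal, I.~Corwin, M.~Hegde. Scaling limit of the colored ASEP and stochastic six-vertex models. arXiv:2403.01341.

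\bibitem[AH]{AH} A.~Aggarwal, J.~Huang. Strong characterization for the Airy line ensemble. {\it Invent. Math.}, 2025.

\bibitem[A]{A} A.~Ahn. Global universality of Macdonald plane partitions. {\it Ann. Inst. H. Poincar\'e Probab. Stat.}, {\bf 56}:1641--1705, 2020.

\bibitem[B]{B} A.~Borodin. Stochastic higher spin six vertex model and Macdonald measures. {\it J. Math. Phys.}, {\bf 59}:023301, 2018.

\bibitem[BC]{BC} A.~Borodin, I.~Corwin. Macdonald processes. {\it Probab. Theory Related Fields}, {\bf 158}:225--400, 2014.

\bibitem[BCGS]{BCGS} A.~Borodin, I.~Corwin, V.~Gorin, S.~Shakirov. Observables of Macdonald processes. {\it Trans. Amer. Math. Soc.}, {\bf 368}:1517--1558, 2016. arXiv:1306.0659.

\bibitem[BO]{BO} A.~Borodin, A.~Okounkov. A Fredholm determinant formula for Toeplitz determinants. {\it Integral Equations Operator Theory}, {\bf 37}:386--396, 2000.

\bibitem[CH]{CH} I.~Corwin, A.~Hammond. Brownian Gibbs property for Airy line ensembles. {\it Invent. Math.}, {\bf 195}:441--508, 2014.

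\bibitem[DNV]{DNV} D.~Dauvergne, M.~Nica, B.~Vir\'ag. Uniform convergence to the Airy line ensemble. {\it Ann. Inst. H. Poincar\'e Probab. Stat.}, {\bf 59}, 2023.

\bibitem[D1]{D1} E.~Dimitrov. KPZ and Airy limits of Hall-Littlewood random plane partitions. arXiv:1602.00727.

\bibitem[D2]{D2} E.~Dimitrov. Two-point convergence of the stochastic six-vertex model to the Airy process. {\it Comm. Math. Phys.}, {\bf 398}, 2023.

\bibitem[FHHSY]{FHHSY} B.~Feigin, K.~Hashizume, A.~Hoshino, J.~Shiraishi, S.~Yanagida. A commutative algebra on degenerate $\mathbb{CP}^1$ and Macdonald polynomials. {\it J. Math. Phys.}, {\bf 50}:095215, 2009.

\bibitem[FS]{FS} P.~L.~Ferrari, H.~Spohn. Step fluctuations for a faceted crystal. {\it J. Stat. Phys.}, {\bf 113}:1--46, 2003.

\bibitem[G]{G} S.~M.~Gorbunov. Gessel-type expansion for the circular $\beta$-ensemble and central limit theorem for the sine-$\beta$ process for $\beta\le2$. arXiv:2510.15172.

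\bibitem[GZ]{GZ} V.~Gorin, L.~Zhang. Interlacing adjacent levels of $\beta$-Jacobi corners processes. {\it Probab. Theory Related Fields}, {\bf 172}:915--981, 2018.

\bibitem[J]{J} N.~Jing. $q$-hypergeometric series and Macdonald functions. {\it J. Algebraic Combin.}, {\bf 3}:291--305, 1994.

\bibitem[K]{K} S.~Koshida. Free field approach to the Macdonald process. arXiv:1905.07087.

\bibitem[M]{M} I.~G.~Macdonald. {\it Symmetric Functions and Hall Polynomials.} 2nd ed. Oxford University Press, 1995.

\bibitem[Mu]{Mu} S.~Murthy. Unitary matrix models, free fermion ensembles, and the giant graviton expansion. {\it Pure Appl. Math. Q.}, {\bf 19}, 2023.

\bibitem[O]{O} A.~Okounkov. Infinite wedge and random partitions. {\it Selecta Math. (N.S.)}, {\bf 7}:57--81, 2001.

\bibitem[OR]{OR} A.~Okounkov, N.~Reshetikhin. Correlation function of Schur process with application to local geometry of a random 3-dimensional Young diagram. {\it J. Amer. Math. Soc.}, {\bf 16}:581--603, 2003.

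\bibitem[PS]{PS} M.~Pr\"ahofer, H.~Spohn. Scale invariance of the PNG droplet and the Airy process. {\it J. Stat. Phys.}, {\bf 108}:1071--1106, 2002.

\bibitem[V]{V} M.~Vuleti\'c. A generalization of MacMahon's formula. {\it Trans. Amer. Math. Soc.}, {\bf 361}:2789--2804, 2009.

\end{thebibliography}
\end{document}
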